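\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wY}{\widetilde{Y}}
\newcommand{\hX}{\widehat{X}}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}

\title{An Abel theorem for oriented real curves}
\author{Claude}
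\date{Autonomous unpublished manuscript}
\keywords{Dividing curves, quantum index, periods, algebraic approximation}

\begin{document}

\begin{abstract}
The quantum index of Mikhalkin and Blomme exists because the areas enclosed by a real curve of type I are periods. We prove the converse on every smooth projective real variety of dimension at least two. An oriented link in the real locus, subject to an open and dense condition, is a limit of curves of type I with their complex orientations if and only if the period obstruction vanishes. We deduce a Lefschetz $(1,1)$ theorem for halves of real curves. In the two-dimensional torus, a link is a limit of curves of type I with purely imaginary boundary points exactly when its logarithmic area lies in $\pi^2\ZZ$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting and quantization of areas}

Let $X$ be a smooth projective real variety of dimension $n\geqslant2$, with complex locus $\CC X$, conjugation $c$ and nonempty real locus $\RR X$. An irreducible real curve in $X$ is \emph{of type I} if the real points disconnect its normalization. Choosing one of the two halves gives an \emph{oriented real curve} $S$. Its boundary $\partial S$ is an oriented closed curve in $\RR X$, and it has a class $[S]\in H_2(\CC X,\RR X)$. This paper answers two questions.
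\begin{itemize}[label=$\circ$]
\item Which oriented links in $\RR X$ are limits of boundaries $\partial S$?
\item Which subgroup of $H_2(\CC X,\RR X)$ do the classes $[S]$ generate?
\end{itemize}

If the type of the curves is ignored, the first question has a classical answer. By a theorem of S.~Akbulut and H.~King, a link can be approximated by real algebraic curves exactly when its class in $H_1(\RR X;\ZZ/2)$ is algebraic, see \cite[Theorem 6.8]{BW}.

Curves of type I are much more rigid. G.~Mikhalkin \cite{Mi} found that in a toric surface, under a condition on the boundary points, the logarithmic area enclosed by $\partial S$ is a half-integer multiple of $\pi^2$. This half-integer is the \emph{quantum index}. T.~Blomme \cite{Bl} extended it to toric varieties of any dimension, where there is one area for each $2$-form. Both authors use it to refine counts of real curves. More recently, I.~Itenberg and E.~Shustin \cite{IS} described the index through the cycle obtained by closing up $S$ with a membrane, and defined it on del Pezzo surfaces. Areas on real K3 surfaces are studied by Itenberg and Mikhalkin in \cite{IM}.

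The mechanism is not specific to toric varieties. A holomorphic $2$-form $\Omega$ vanishes on $S$. So if $\partial S$ bounds a chain $M$ in $\RR X$, the area $\int_M\Omega$ is the period of $\Omega$ on the closed cycle $M-S$. We show that this constraint, together with the algebraicity of $S-cS$, is the only one.

\subsection{Approximation by oriented real curves}

Let $\gamma$ be an oriented link in $\RR X$. A \emph{filling} of $\gamma$ is a homology class of $2$-chains $\Sigma$ in $\CC X$ with boundary $\gamma$. Its \emph{periods} are the integrals over $\Sigma$ of the holomorphic $2$-forms. It has \emph{algebraic double} if $\Sigma-cS$, with $S$ replaced by $\Sigma$, that is the cycle $\Sigma-c\Sigma$, is homologous through anti-invariant chains to a real algebraic $1$-cycle. The link is \emph{regular} if no nonzero real holomorphic $2$-form has the tangent lines of $\gamma$ in its kernel. Regular links are open and dense, and on a K3 surface all links are regular. Precise definitions are in section \ref{sec periods}. Let $h$ be a very ample real class.

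\begin{theom}[\ref{thm main}]
Let $\Sigma$ be a filling of a regular link $\gamma$. The following are equivalent.
\begin{itemize}[label=$\circ$]
\item The periods of $\Sigma$ vanish and its double is algebraic.
\item There are oriented real curves $S_j$ with $\partial S_j\to\gamma$ in the $C^\infty$ topology and $[S_j]\in\Sigma+\ZZ h^{n-1}$.
\end{itemize}
If $X$ is a surface, the vanishing of the periods suffices.
\end{theom}

This is an analogue of Abel's theorem, with a link in place of a divisor and $2$-forms in place of $1$-forms. If the class of the curves is not prescribed, the condition becomes that $\gamma$ has fillings with algebraic double and arbitrarily small periods (Corollary \ref{cor criterion}).

\begin{expl}
Take a real quartic surface of Picard number one whose real locus is connected of genus $10$. The holomorphic $2$-form is an area form on $\RR X$. A circle which cuts $\RR X$ in two is a limit of oriented real curves if and only if one of the two parts has exactly one third of the total area (Proposition \ref{prop quartic}). In contrast, every such circle is a limit of real algebraic curves.
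\end{expl}

On surfaces the method also handles forms with logarithmic poles. This gives the converse of Mikhalkin's theorem for compact curves.

\begin{theom}[\ref{thm torus}]
An oriented link in $(\RR^*)^2$ is a limit of oriented real plane curves with purely imaginary boundary points if and only if its logarithmic area belongs to $\pi^2\ZZ$.
\end{theom}

\begin{rem}
The earlier approximation results that we know for curves of type I use rational curves. J.~Bochnak and W.~Kucharz \cite{BK} treat rational varieties, and O.~Benoist and O.~Wittenberg \cite{BW2} treat several classes of rationally connected varieties. Such varieties have no holomorphic $2$-forms. Here $X$ is arbitrary and may contain no rational curve.
\end{rem}

\subsection{Homology classes and complex orientations}

The second question has an answer in the style of the Lefschetz $(1,1)$ theorem.

\begin{theom}[\ref{thm classes}]
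The classes of oriented real curves generate the group of all classes in $H_2(\CC X,\RR X)$ with algebraic double. This group has finite index in the group of classes whose double is a Hodge class. The two groups coincide if $X$ is a surface.
\end{theom}

In particular, if $H_1(\CC X)=0$, a class in $H_1(\RR X;\ZZ)$ is the complex orientation class of a curve of type I exactly when its reduction modulo $2$ is algebraic (Corollary \ref{cor orientations}). A relative Hodge question was raised by R.~Harvey and B.~Lawson \cite{HL} for holomorphic chains with a fixed boundary. In our setting the boundary is free to move in $\RR X$.

\begin{rem}
We give no bound on the degree or genus of the curves, and the curves may be singular. Singularities cannot be avoided in general. Indeed, Rokhlin's formula \cite{Ro} bounds the degree of a smooth plane curve of type I in terms of its number of real components.
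\end{rem}

The proof on a surface follows the plan of Poincar\'e and Lefschetz \cite{Le}: the curve is built as a family of divisors on the members of a pencil. Here the family has to jump by $\gamma$ across the real members. This is a nonlinear Riemann--Hilbert problem, which we solve by combining a Fredholm argument with Runge's theorem. In higher dimension we move the filling onto an auxiliary surface. That surface has many new $2$-forms, and we cancel their periods using Deligne's monodromy theorem.

\medskip

Section \ref{sec periods} introduces periods and doubles. Section \ref{sec results} states the two existence theorems and derives the other results from them. Section \ref{sec ingredients} collects the tools, and section \ref{sec proof} proves the existence theorems.

\section{Periods of a link}\label{sec periods}

\subsection{Setting and definition}

Unless stated otherwise, ambient varieties are smooth, projective, geometrically connected, defined over $\RR$, of dimension at least $2$, and have real points. Homology has integer coefficients. We use the letter $h$ for a very ample real line bundle and for its class.

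An \emph{oriented real curve} in $X$ consists of a smooth real curve $C$ of type I, a real morphism $C\to X$ which is birational onto its image, and the closure $S$ of one component of $\CC C\setminus\RR C$. A \emph{link} is a smooth embedding $\gamma:\Gamma\to\RR X$ of a nonempty closed oriented $1$-manifold. We write $\partial S_j\to\gamma$ if there are orientation preserving diffeomorphisms $\Gamma\simeq\partial S_j$ for which the maps $\Gamma\to\RR X$ converge to $\gamma$ in $C^\infty$. We then call $\gamma$ a \emph{limit of oriented real curves}.

Let $V(X)$ be the real vector space of holomorphic $2$-forms with $c^*\Omega=\overline\Omega$. These forms are closed, and they are real on $\RR X$.

\begin{defi}
A \emph{filling} of $\gamma$ is a class $\Sigma\in H_2(\CC X,\Gamma)$ with $\partial\Sigma=[\Gamma]$. Its \emph{period} is
$$\per(\gamma,\Sigma)=\Big(\Omega\mapsto\int_\Sigma\Omega\Big)\in V(X)^*\otimes\CC.$$
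The link is \emph{regular} if the only $\Omega\in V(X)$ with $\Omega(\cdot,\dot\gamma)=0$ all along $\gamma$ is $0$.
\end{defi}

A form of $V(X)$ is determined by its contractions with finitely many general tangent vectors, and open subsets of $\RR X$ are Zariski dense. Hence regular links form an open and dense set.

Fillings of nearby links are identified through a small isotopy in $\RR X$, and we keep the same letter for them. If $\gamma$ moves with velocity $\xi$, the derivative of the period is the real functional
\begin{equation}\label{eq variation}
\Omega\longmapsto\int_\Gamma\Omega(\xi,\dot\gamma).
\end{equation}
The imaginary part of the period depends only on the class $\alpha$ of $\Sigma$ in $H_2(\CC X,\RR X)$. We denote it by $\im\per(\alpha)$.

\subsection{Doubles}

Let $A\to M$ be an equivariant map of spaces with an involution $c$. We regard it as an inclusion by means of the mapping cylinder, and write $\RR A$, $\RR M$ for the fixed sets. In the singular chain complex $C=C_*(M,A)$, consider the subcomplex $C^\inv$ of invariant chains and the subcomplexes $C^\pm=(1\pm c)C$. Their homology groups are denoted by $H_*^\inv(M,A)$ and $H^\pm_*(M,A)$. They are invariant under equivariant homotopy and have the usual exact sequences of pairs and triples.

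The involution permutes the singular simplices, and fixes exactly those contained in $\RR M$. So we have the exact sequences of Smith theory:
\begin{gather}
0\to C^\inv\to C\xrightarrow{1-c}C^-\to0,\label{eq s1}\\
0\to C^-\to C\xrightarrow{1+c}C^+\to0,\label{eq s2}\\
0\to C^+\to C^\inv\xrightarrow{\ \rho\ }C_*(\RR M,\RR A;\ZZ/2)\to0.\label{eq s3}
\end{gather}
Here $\rho$ keeps the fixed simplices and reduces their coefficients modulo $2$.

\begin{defi}
Let $\alpha\in H_2(\CC X,\RR X)$ be represented by a chain $\Sigma$. The \emph{double} of $\alpha$ is the class of $(1-c)\Sigma$ in $H_2^-(\CC X)$. It is \emph{algebraic} if it lies in the image of $H_2^-(\CC Z)$ for some real morphism $Z\to X$ from a smooth projective real curve, possibly disconnected.
\end{defi}

The classes with algebraic double form a subgroup. We use the same terms for fillings.

\begin{lem}\label{lem smith}
If $H_0(M,A)=H_1(M,A)=0$, then $H_0^+(M,A)=H_1^+(M,A)=0$. If in addition $H_2(M,A)=0$ and $A$ meets every path component of $\RR M$, then $H_2^+(M,A)=0$.
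\end{lem}

\begin{proof}
We omit the pair from the notation. The groups $H_0^\pm$ are quotients of $H_0$, so they vanish. Then \eqref{eq s2} gives $H_1^+=0$. Under the additional hypotheses, \eqref{eq s3} gives $H_0^\inv=0$. Then \eqref{eq s1} gives $H_1^-=0$, and \eqref{eq s2} gives $H_2^+=0$.
\end{proof}

\subsection{First properties}

\begin{prop}\label{prop necessary}
Oriented real curves and complex algebraic curves have algebraic double and zero periods. If $\alpha$ has algebraic double, then $\im\per(\alpha)=0$. If $\im\per(\alpha)=0$, then a positive multiple of $\alpha$ has algebraic double.
\end{prop}

\begin{proof}
The first assertion is clear. For $\Omega\in V(X)$, the integral of $\Omega$ over $(1-c)\Sigma$ is $2i\im\int_\Sigma\Omega$. Thus $\im\per(\alpha)=0$ means that the double is a Hodge class, and the second assertion follows. By the Lefschetz $(1,1)$ theorem and the hard Lefschetz theorem, a Hodge class in $H_2(\CC X;\QQ)$ is a rational combination $\sum a_i[C_i]$ of complex curves. If it is anti-invariant, it equals $\frac12\sum a_i(1-c)[C_i]$. The last assertion follows, because $H_2^-(\CC X)\otimes\QQ$ is the anti-invariant part of $H_2(\CC X;\QQ)$.
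\end{proof}

Regularity lets us correct small errors in the periods. Fix a Riemannian metric on $\RR X$.

\begin{lem}\label{lem correcting}
Let $\Sigma$ be a filling of a regular link $\gamma$. There are a vector field $\xi$ along $\gamma$ and functions $\psi_j$ on $\Gamma$, for $1\leqslant j\leqslant\dim V(X)$, all vanishing on some arc, with the following property. For the family
$$\gamma_x=\exp_\gamma\Big(\sum_j x_j\psi_j\,\xi\Big),$$
the map $x\mapsto\re\per(\gamma_x,\Sigma)\in V(X)^*$ has invertible differential at $0$.
\end{lem}

\begin{proof}
By regularity, there are points $\theta_j\in\Gamma$ and tangent vectors $\xi_j$ such that the functionals $\Omega\mapsto\Omega(\xi_j,\dot\gamma(\theta_j))$ form a basis of $V(X)^*$. After a small move, the $\theta_j$ are distinct. Choose $\xi$ with $\xi(\theta_j)=\xi_j$, take for $\psi_j$ a narrow bump at $\theta_j$, and use \eqref{eq variation}.
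\end{proof}

We call $(\gamma_x)$ a \emph{correcting family}. By the inverse function theorem, it realizes every small real change of the period. Moreover, every family close enough to it contains a link, with $x$ small, whose period is exactly $\per(\gamma,\Sigma)$.

\begin{lem}\label{lem representative}
Every $\alpha\in H_2(\CC X,\RR X)$ is the class of a filling $\Sigma$ of a regular link $\gamma$ with $\re\per(\gamma,\Sigma)=0$.
\end{lem}

\begin{proof}
Fix a regular link $\gamma_0$ in a small ball $U\subset\RR X$, and fill it inside $U$. Represent $\alpha$ by a chain whose boundary is a collection $\gamma_1$ of smooth loops in $\RR X\setminus\overline U$. The periods of sums of smooth discs in $\RR X\setminus\overline U$ form a subgroup of $V(X)^*$. It has nonempty interior by Lemma \ref{lem correcting}, so it is all of $V(X)^*$. After adding such discs, the total period of $\gamma_0\cup\gamma_1$ has zero real part.

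Now make $\gamma_1$ embedded by a small perturbation, and if $n=2$ by smoothing its crossings according to the orientation. This changes the period by an arbitrarily small real amount. We cancel the change with a correcting family of $\gamma_0$.
\end{proof}

\section{Existence of oriented real curves}\label{sec results}

\subsection{Approximation results}

We begin with surfaces, where we allow poles. Let $Y$ be a surface and $D\subset Y$ a real nodal curve, possibly empty. Let $V(Y,D)$ be the space of real sections of $K_Y+D$. Suppose given a complex section $s_0$ of $h|_D$, with conjugate $\bar s_0$, such that:
\begin{itemize}[label=-]
\item $s_0$ and $\bar s_0$ have no common zero, and do not vanish at the nodes of $D$;
\item the map $s_0/\bar s_0:D\to\PP^1$ is unramified on both branches at each node.
\end{itemize}
If $D$ is empty there is no condition.

\begin{theo}\label{thm surface}
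Let $\gamma$ be a link in $\RR Y\setminus D$ along which no nonzero form of $V(Y,D)$ vanishes identically. Let $\Sigma\in H_2(\CC Y\setminus D,\Gamma)$ be a filling on which all these forms have zero integral. Then there are oriented real curves $S_j$ such that $\partial S_j\to\gamma$, the half $S_j$ meets $D$ only at zeros of $s_0$, and $[S_j]\in\Sigma+\ZZ h$ in $H_2(\CC Y,\Gamma)$.
\end{theo}

On a surface, the hypothesis on $\gamma$ is the same as regularity. Lemma \ref{lem correcting} holds for $V(Y,D)$ with the same proof.

\begin{theo}\label{thm main}
Let $X$ have dimension $n\geqslant2$, and let $\Sigma$ be a filling of a regular link $\gamma$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\per(\gamma,\Sigma)=0$ and $\Sigma$ has algebraic double.
\item There are oriented real curves $S_j$ with $\partial S_j\to\gamma$ and $[S_j]\in\Sigma+\ZZ h^{n-1}$ in $H_2(\CC X,\Gamma)$.
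\end{enumerate}
If $n=2$, they are also equivalent to $\per(\gamma,\Sigma)=0$.
\end{theo}

The implication (ii)$\Rightarrow$(i) follows from Proposition \ref{prop necessary} and the continuity of periods. The rest of the two theorems is proved in section \ref{sec proof}. We first draw the consequences.

Let $\Lambda(\gamma)\subset V(X)^*$ be the set of periods of the fillings of $\gamma$ with algebraic double. It is either empty or a coset of a finitely generated group which depends only on $X$.

\begin{coro}\label{cor criterion}
A regular link $\gamma$ is a limit of oriented real curves if and only if $0$ lies in the closure of $\Lambda(\gamma)$.
\end{coro}

\begin{proof}
Suppose $\partial S_j\to\gamma$. Then $S_j$, completed by a thin real cylinder, is a filling of $\gamma$ with algebraic double. Its period is that of the cylinder, so it tends to $0$. Conversely, a correcting family cancels any small element of $\Lambda(\gamma)$ by a small move of $\gamma$. Theorem \ref{thm main} applies to the moved link.
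\end{proof}

\subsection{Classes of halves}

\begin{theo}\label{thm classes}
A class $\alpha\in H_2(\CC X,\RR X)$ has algebraic double if and only if $\alpha+mh^{n-1}$ is the class of an oriented real curve for some $m\in\ZZ$. The classes of oriented real curves generate the group of all classes with algebraic double. This group has finite index in the kernel of $\im\per$, and equals this kernel if $n=2$.
\end{theo}

\begin{proof}
The first assertion follows from Proposition \ref{prop necessary}, Lemma \ref{lem representative} and Theorem \ref{thm main}. If $n=2$, the same argument needs only $\im\per(\alpha)=0$. The statement on the index follows from Proposition \ref{prop necessary}.

Taking $\alpha=0$ gives a curve $S_0$ of class $m_0h^{n-1}$, and $m_0>0$ because its double has positive degree. Apply the first assertion to any $\alpha$ with algebraic double, with $m_0h$ in place of $h$. We get a curve $S$ with $[S]-\alpha\in\ZZ[S_0]$.
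\end{proof}

Recall that a class in $H_1(\RR X;\ZZ/2)$ is \emph{algebraic} if it equals $g_*[\RR Z]$ for a real morphism $g:Z\to X$ from a smooth projective curve, possibly disconnected.

\begin{coro}\label{cor orientations}
Assume $H_1(\CC X)=0$. A class in $H_1(\RR X)$ is of the form $[\partial S]$ if and only if its reduction modulo $2$ is algebraic. If moreover $V(X)=0$, every link which is algebraic modulo $2$ is a limit of oriented real curves, whatever its orientation.
\end{coro}

\begin{proof}
Necessity is clear. By Theorems \ref{thm classes} and \ref{thm main}, it remains to show that a cycle $\gamma$ with $[\gamma]\equiv g_*[\RR Z]$ modulo $2$ bounds a chain with algebraic double.

Triangulate $\CC Z$ equivariantly, so that $\RR Z$ is a subcomplex and no triangle is invariant. Pick one triangle in each conjugate pair. This writes the fundamental cycle as $(1-c)z$. The cycle $\partial z$ is invariant and $\rho(\partial z)=\RR Z$. Lemma \ref{lem smith}, applied to $\CC X$ and a real point, gives $H_1^+(\CC X)=0$. So \eqref{eq s3} shows that $\gamma-g_*\partial z=\partial T$ for an invariant chain $T$. The chain $g_*z+T$ has boundary $\gamma$ and double $g_*(1-c)z$.
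\end{proof}

\subsection{Two quantized cases}

Let $(x:y:z)$ be coordinates on $\PP^2$. On the three coordinate lines we use the coordinates $x/y$, $y/z$ and $z/x$. A curve has \emph{purely imaginary boundary points} if it meets these lines only at points with coordinate in $i\RR^*$. Put $\Omega=\frac{dx}{x}\wedge\frac{dy}{y}$ in the chart $z=1$. A link in $(\RR^*)^2$ bounds a chain $M$ in $(\RR^*)^2$, and its \emph{logarithmic area} is $\int_M\Omega$.

\begin{theo}\label{thm torus}
A link in $(\RR^*)^2$ is a limit of oriented real curves in $\PP^2$ with purely imaginary boundary points if and only if its logarithmic area belongs to $\pi^2\ZZ$. In that case, all the boundary points can be taken with coordinate $\pm i$.
\end{theo}

\begin{proof}
By the residue formula, the integral of $\Omega$ over a thin tube around a path $\beta$ of a coordinate line tends to $\pm2\pi i\int_\beta du/u$, where $u$ is the coordinate on that line.

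Necessity is due to Mikhalkin \cite[Theorem 3.1]{Mi}, and we recall an argument. Let $M$ be a real chain bounded by $\partial S$. Subtract from $S-M$ a multiple of a general real line, so as to get a cycle of degree $0$. Join its intersection points with each coordinate line by paths, and attach tubes along them. The result is a cycle in $(\CC^*)^2$, so its period lies in $4\pi^2\ZZ$. Complex curves contribute nothing. The paths have real or purely imaginary ends, so the real part of the contribution of each tube tends to an element of $\pi^2\ZZ$. Hence $\int_M\Omega\in\pi^2\ZZ$, and this condition passes to limits.

For sufficiency, let $Y$ be the blow-up of $\PP^2$ at the six points with coordinate $\pm i$, and let $D$ be the strict transform of the three lines. Then $K_Y+D$ is trivial and $V(Y,D)=\RR\Omega$. Let $p_1,p_2,p_3\in D$ be the points with coordinate $i$. Take $h=4(aH-E)$, where $H$ is the class of a line, $E$ is the total exceptional divisor and $a$ is large. The line $x+y+z=0$ meets $D$ at the points with coordinate $-1$. Since $-1$ and $\pm i$ are fourth roots of unity, $h|_D$ has a section $s_0$ with divisor $4(a-2)(p_1+p_2+p_3)$. On each line, $s_0/\bar s_0$ is a constant times a power of $(u-i)/(u+i)$. So $s_0$ satisfies the conditions preceding Theorem \ref{thm surface}.

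The three coordinates of the boundary points of a line have product $-1$. Hence the strict transform of the line through $p_1$ and $p_2$ meets $D$ in a single point, which has coordinate $1$. Subtract from it the exceptional curve through $p_3$, and attach a tube along the quarter circle from $1$ to $i$. We get a cycle in $\CC Y\setminus D$ with period $\pm\pi^2$. If the area of the link lies in $\pi^2\ZZ$, adding a multiple of this cycle to $M$ gives a filling with zero period. Theorem \ref{thm surface} concludes.
\end{proof}

There are real quartic surfaces with connected real locus of genus $10$ \cite{Kh}. A very general one has Picard number one.

\begin{prop}\label{prop quartic}
Let $X$ be such a quartic, of Picard number one. Normalize $\Omega\in V(X)$ so that $\RR X$ has area $1$. Let $M\subset\RR X$ be a smooth compact subsurface with nonempty boundary. Then $\partial M$ is a limit of oriented real curves if and only if $M$ has area $\frac13$ or $\frac23$.
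\end{prop}

\begin{proof}
By the Lefschetz formula, $c$ has trace $\chi(\RR X)-2=-20$ on $H_2(\CC X)\simeq\ZZ^{22}$. So the invariant lattice has rank one, say $\ZZ v$. It contains $[\RR X]$, which has square $-\chi(\RR X)=18$. It is even and its discriminant group is killed by $2$. Therefore $v^2=2$, and $[\RR X]=3v$ for a suitable sign of $v$.

The fillings of $\partial M$ with algebraic double are the classes $M-w$, where $w\in H_2(\CC X)$ and $w-cw=lh$ is a multiple of the hyperplane class. Write $w+cw=jv$. Then $4w^2=2j^2+4l^2$, so $j$ is even and $\int_w\Omega=j/6\in\frac13\ZZ$. All these values are reached by $w\in\ZZ v$. Thus $\Lambda(\partial M)=\int_M\Omega+\frac13\ZZ$, and Corollary \ref{cor criterion} applies.
\end{proof}

\section{Ingredients for the proof}\label{sec ingredients}

In sections \ref{sec pencil} to \ref{sec divisors} we are in the setting of Theorem \ref{thm surface}. We may assume that $\gamma$ is real analytic. Indeed, a real analytic family close to a correcting family contains a link with zero period.

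\subsection{A pencil transverse to the link}\label{sec pencil}

We shall twice use the following form of the Weierstrass theorem. Let $q$ be the sum of the squares of the coordinates in the embedding given by $h$. Every smooth function on the real locus is a $C^\infty$ limit of functions $P/q^m$, with $P$ homogeneous of degree $2m$. We can increase $m$ without changing the function, by multiplying $P$ by a power of $q$.

Let $\TT\subset\CC$ be the unit circle, oriented counterclockwise.

\begin{lem}\label{lem pencil}
For some $k\geqslant3$ there is a complex section $s$ of $h^{\otimes k}$ such that:
\begin{enumerate}[label=(\roman*)]
\item $s|_D$ is a nonzero multiple of $s_0^k$;
\item $s$ does not vanish on $\gamma$, and $s/\bar s:\Gamma\to\TT$ is an orientation preserving covering;
\item the pencil $\langle s,\bar s\rangle$ has transverse base points outside $D$, and all its members are integral.
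\end{enumerate}
\end{lem}

\begin{proof}
Choose an orientation preserving covering $\zeta:\Gamma\to\TT$. For large even $k$, there is a section $s'$ vanishing on $D$ such that $s'/q^{k/2}$ is $C^1$-close to $\zeta$ on $\gamma$. Add to $s'$ a small multiple of an extension of $s_0^k$. Then (i) holds. So does (ii), because $s/\bar s$ is close to $\zeta^2$.

Let $\mathfrak l$ be the linear system of sections whose restriction to $D$ lies in $\langle s_0^k,\bar s_0^k\rangle$. Small changes of $s'$ give a Zariski dense set of pencils in $\mathfrak l$. So it suffices to check (iii) for a general pencil of $\mathfrak l$. The claim on base points is Bertini's theorem.

For large $k$, each of the following conditions has codimension at least $2$ in $\mathfrak l$.
\begin{itemize}[label=-]
\item The member has two singular points outside $D$, or one which is not a node. Indeed, the sections vanishing on $D$ separate the jets involved.
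\item The member contains $D$, when $D\neq\emptyset$.
\item The member does not contain $D$ and is singular at a point of $D$. This point must be one of the finitely many ramification points of $(s_0/\bar s_0)^k$, so it is smooth on $D$. The vanishing of the section and of its normal derivative are then independent conditions.
\end{itemize}
Thus each member of a general pencil is smooth or has a single node. Suppose such a member splits as $A+B$. Then $A\cdot B\leqslant1$, so $A^2=kh\cdot A-A\cdot B\geqslant k-1$, and likewise $B^2\geqslant k-1$. This contradicts the Hodge index inequality $A^2B^2\leqslant(A\cdot B)^2$.
\end{proof}

Blow up the base points. We get a fibration $\phi=s/\bar s:\wY\to\PP^1$ with integral fibers $Y_t$ of arithmetic genus $g$. The real locus lies over $\TT$. Choose two exceptional curves $E_0$ and $E_1$, and put $D'=D\sqcup E_0$. The curve $D'$ is finite over $\PP^1$, say of degree $a$. By Hartogs' theorem,
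$$H^0(\wY,K_{\wY}+D')=V(Y,D)\otimes\CC.$$
We represent $\Sigma$ away from the base points, and view it in $\wY\setminus D'$.

Write $\Delta_+=\{|t|\leqslant1\}$ and $\Delta_-=\{|t|\geqslant1\}$, the latter including $\infty$. Let $U_\pm\supset\Delta_\pm$ be slightly larger open discs. The complexification of $\gamma$ is a smooth complex curve $Z_\gamma$, disjoint from $D'$ and $E_1$. It is an unramified covering of the annulus $U_+\cap U_-$, say of degree $b$. We write $\gamma_t$ for its fiber over $t$.

\subsection{The line bundle of a filling}

The next lemma is the only place in the proof of Theorem \ref{thm surface} where the vanishing of the periods is used.

\begin{lem}\label{lem bundle}
There are holomorphic line bundles $L_\pm$ on $\phi^{-1}(U_\pm)$, trivialized along $D'$, and an isomorphism $L_+\simeq L_-(Z_\gamma)$ over $U_+\cap U_-$ which respects the trivializations, with the following property. The line bundle $L$ on $\wY\setminus\gamma$ glued from $L_+$ over $\Delta_+$ and $L_-$ over $\Delta_-$ has Chern class dual to $\Sigma$.
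\end{lem}

\begin{proof}
Let $Z_+$ and $Z_-$ be the parts of $Z_\gamma$ where $|t|<1$ and $|t|>1$. By Lemma \ref{lem pencil}(ii), $Z_+$ induces the given orientation on $\gamma$.

By duality, $\Sigma$ is a class in $H^2(\wY\setminus\gamma,D')$. It defines a smooth complex line bundle $L$ on $\wY\setminus\gamma$, trivialized near $D'$. On a punctured tubular neighborhood of $\gamma$, line bundles are classified by their degrees on the linking spheres. Since $\partial\Sigma=[\Gamma]$, we can identify $L$ with $\OO(Z_+)$ there.

Choose a smooth section $\sigma$ of $L$, transverse to zero, which equals the canonical section of $\OO(Z_+)$ near $\gamma$ and the trivializing section near $D'$. The closure of its zero set is a surface with boundary $\gamma$ which represents $\Sigma$. Choose a connection $\nabla$ such that $\nabla^{0,1}$ is the holomorphic structure of $\OO(Z_+)$ near $\gamma$, and $\nabla\sigma=0$ near $D'$. Let $F$ be its curvature. The $(0,2)$ part of the Poincar\'e--Lelong formula is the identity of currents
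$$\bar\partial\big(\nabla^{0,1}\sigma/\sigma\big)=F^{0,2}+2\pi i\,[\sigma=0]^{0,2}.$$
All three terms vanish near $\gamma$ and near $D'$. So the identity holds on $\wY$, and we may pair it with any $\Omega\in H^0(K_{\wY}+D')$. This gives
$$\int_{\wY}F^{0,2}\wedge\Omega=-2\pi i\int_\Sigma\Omega=0.$$
By Serre duality, $F^{0,2}=\bar\partial\beta$ for a smooth $(0,1)$-form $\beta$ on $\wY$ with values in $\OO(-D')$. The operator $\nabla^{0,1}-\beta$ is integrable, and makes $L$ holomorphic.

Near a point of $D'$ with local equation $f$, we can write $\beta=\bar\partial(fu)$ with $u$ smooth. Then $e^{fu}\sigma$ is a holomorphic frame which equals $\sigma$ on $D'$. So $\sigma|_{D'}$ is a holomorphic trivialization. Near $\gamma$, the bundle $L(-Z_+)$ is the trivial bundle with the operator $\bar\partial-\beta$, so it extends holomorphically across $\gamma$. We take for $L_-$ the extension of $L(-Z_+)$ over $U_-$, and for $L_+$ the corresponding extension of $L(Z_-)$ over $U_+$.
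\end{proof}

We twist $L_\pm$ by a large multiple of $E_1$. This does not change the image of $\Sigma$ in $Y$. If $d$ is the degree of $L_+$ on the fibers, we may thus assume $d-b\geqslant2g+a$.

\subsection{Divisors on the fibers}\label{sec divisors}

The fibration $\phi$ has integral fibers and the section $E_0$. So its relative Picard scheme exists, is smooth over $\PP^1$, and carries a Poincar\'e bundle trivialized along $E_0$ \cite{Kl}.

Let $\mathcal P^e\to\PP^1$ be the space of line bundles $\mathcal L$ of degree $e$ on a fiber, equipped with a trivialization $\tau$ along $D'$. It is the space of trivializations of the Poincar\'e bundle along $D$, hence it is smooth over $\PP^1$. The pairs $(\mathcal L,\tau)$ have no automorphisms. The space $\mathcal P^0$ is a family of commutative groups. Its Lie algebra is the vector bundle $R=R^1\phi_*\OO(-D')$, of rank $\kappa=g+a-1$, and we have an exponential map $\exp:R\to\mathcal P^0$.

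Let $\mathcal H^e\to\PP^1$ be the space of effective Cartier divisors of degree $e$ on a fiber which are disjoint from $D'$. Such a divisor is the same as a pair $(\mathcal L,\tau)$ together with a section of $\mathcal L$ which equals $\tau$ on $D'$. For $e\geqslant2g+a$, Riemann--Roch shows that $\mathcal H^e\to\mathcal P^e$ is an affine bundle, directed by the spaces $H^0(Y_t,\mathcal L(-D'))$ of dimension $e-\kappa$.

The bundles $L_+$ and $L_-$ define holomorphic sections $\nu_+$ of $\mathcal P^d$ and $\nu_-$ of $\mathcal P^{d-b}$. Trivialize $R$ over $U_+$ and over $U_-$, and pull back the affine bundles by $(t,v)\mapsto\exp(v)\nu_\pm(t)$. The base $U_\pm\times\CC^\kappa$ is Stein and contractible, so the pullbacks are trivial. We obtain local biholomorphisms over $U_\pm$,
$$\chi_+:U_+\times\CC^\kappa\times\CC^{d-\kappa}\to\mathcal H^d,\qquad
\chi_-:U_-\times\CC^\kappa\times\CC^{d-b-\kappa}\to\mathcal H^{d-b}.$$
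For each point of $\gamma_t$, the vectors $w$ such that $\chi_-(t,0,w)$ contains this point form a complex hyperplane. As $\gamma$ has real dimension one, these hyperplanes do not fill the space. After a translation, we may assume that $\chi_-(t,0,0)$ is disjoint from $\gamma_t$ for all $t\in\TT$.

Finally, relative duality identifies $V(Y,D)\otimes\CC$ with $H^0(\PP^1,R^*\otimes K_{\PP^1})$, by writing $\Omega=\omega_t\wedge dt$. For a section $v$ of $R$ over $\TT$, set
$$\langle v,\Omega\rangle=\int_\TT\omega_t(v(t))\,dt.$$
Fix an integer $\ell\geqslant2$, and let $\HH$ be the Sobolev space $W^{\ell,2}(\TT,\CC)$. We need two standard facts.
\begin{enumerate}[label=(\alph*)]
\item A section $v$ of class $\HH$ pairs to zero with every $\Omega$ if and only if $v=v_++v_-$, where $v_\pm$ is of class $\HH$ and extends holomorphically over $\Delta_\pm$. To see this, split $R$ into line bundles and expand in Fourier series.
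\item The differential of the Abel map sends a tangent vector of $Y_t\setminus D'$ to the evaluation of $1$-forms on this vector. We normalize duality so that no constant appears. Hence, if a link transverse to the fibers moves with a velocity $\xi$ tangent to the fibers, its class in $\mathcal P^b$ moves with a velocity $\dot v$ such that
$$\langle\dot v,\Omega\rangle=\int_\Gamma\Omega(\xi,\dot\gamma).$$
\end{enumerate}

\subsection{Density of vanishing periods}

We turn to the tools needed in higher dimension. Let $W$ be a real threefold embedded in a projective space, and $Y$ a smooth real hyperplane section. Let $H\subset H^2(\CC Y;\QQ)$ be the vanishing cohomology, that is, the orthogonal complement of $H^2(\CC W;\QQ)$. Write $H_\pm$ for the eigenspaces of $c$ on $H$. Let $\Lambda_Y$ be the group of $c$-invariant classes in the kernel of $H_2(\CC Y)\to H_2(\CC W)$. Their periods are real and vanish on $V(W)$.

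We use two facts about the monodromy group of the family of smooth complex hyperplane sections. It acts absolutely irreducibly on $H$ \cite[Chapter 3]{Vo}. Its image is either finite or Zariski dense in the orthogonal group of $H$ \cite[Th\'eor\`eme 4.4.1]{De}.

\begin{lem}\label{lem density}
Let $\mathcal B$ be an open ball in the space of smooth real hyperplane sections, on which $\dim H_+>\dim H^{2,0}$. For $Y$ in a dense subset of $\mathcal B$, the periods of $\Lambda_Y$ are dense in the annihilator of $V(W)$ in $V(Y)^*$.
\end{lem}

\begin{proof}
Put $m=\dim H^{2,0}$. We may assume $m>0$. The involution $c$ exchanges $H^{2,0}$ and $H^{0,2}$, so the hypothesis forces $H^{1,1}\neq0$. Hence the intersection form on $H$ is indefinite. A finite group preserves a definite form, and by irreducibility all invariant forms are proportional. Therefore the monodromy is Zariski dense.

Suppose that the periods of $\Lambda_Y$ are not dense. Then some nonzero $\Omega\in V(Y)\cap H^{2,0}$ takes integer values on $\Lambda_Y$. The class $\re\Omega$ lies in $H_+\otimes\RR$, and $\Lambda_Y$ spans the dual space. So $v=\re\Omega$ belongs to $H_+$. Since $\im\Omega$ is anti-invariant, we get
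\begin{equation}\label{eq incidence}
H^{2,0}\cap N_v\neq0,\qquad\text{where }N_v=\CC v\oplus(H_-\otimes\CC).
\end{equation}

Fix $v\in H_+$. Lift $\mathcal B$ to the universal cover of the space of smooth complex hyperplane sections, where $H$ is constant. There \eqref{eq incidence} defines a closed complex analytic subset. We claim that this subset is proper. Otherwise $\mu H^{2,0}\cap N_v\neq0$ for every monodromy operator $\mu$, and hence for every $\mu\in O(H\otimes\CC)$.

Let $Q\subset\PP(H\otimes\CC)$ be the quadric of isotropic lines, which is homogeneous. The subspace $N_v$ has codimension at least $m$. It is not isotropic, because $H_-$ is nonzero and nondegenerate. So $\PP(N_v)\cap Q$ has codimension at least $m$ in $Q$, whereas $\PP(H^{2,0})\subset Q$ has dimension $m-1$. A general translate of the latter is therefore disjoint from the former. This contradiction proves the claim.

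The ball $\mathcal B$ is totally real of maximal dimension, so a proper analytic subset meets it in a nowhere dense set. There are countably many $v$, and Baire's theorem concludes.
\end{proof}

\subsection{Surfaces containing a membrane}

\begin{prop}\label{prop auxiliary}
Let $\hX$ be a real variety of dimension $r+2\geqslant3$, with a very ample real class $\hat h$. Let $Z\subset\hX$ be a smooth real curve, possibly disconnected. Let $F\subset\RR\hX$ be a compact surface with trivial normal bundle. Assume that each component of $\RR Z$ is either interior to $F$ or disjoint from $F$. Fix a $C^\infty$ neighborhood of the inclusion of $F$.

For every large even $k$ there is a smooth real surface $Y\supset Z$, cut out by $r$ equations of degree $k$, such that:
\begin{enumerate}[label=(\roman*)]
\item some embedding $F\to\RR Y$ lies in the given neighborhood and is the identity on $F\cap\RR Z$;
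\item the periods of the invariant classes in the kernel of $H_2(\CC Y)\to H_2(\CC\hX)$ are dense in the annihilator of $V(\hX)$ in $V(Y)^*$.
\end{enumerate}
The equations can be taken in any nonempty Zariski open subset of $H^0(I_Z(k))^r$.
\end{prop}

\begin{proof}
There is a smooth map $\Phi:\RR\hX\to\RR^r$ which vanishes on $F\cup\RR Z$ and is a submersion along this set. Along $F$ this is the triviality of the normal bundle. Along the other components of $\RR Z$, we use that a bundle of rank $r+1$ on a circle has $r$ independent sections. After a perturbation away from $F\cup\RR Z$, the value $0$ is regular.

Let $s_j$ be real generators of $I_Z(k_0)$, with $k_0$ even. By Hadamard's lemma and a partition of unity, $\Phi=\sum_j\Phi_js_j/q^{k_0/2}$ for smooth maps $\Phi_j$. We approximate the $\Phi_j$ by the Weierstrass theorem. For all large even $k$, we get a nonempty open set of real $r$-tuples in $H^0(I_Z(k))^r$ whose quotients by $q^{k/2}$ lie in a prescribed neighborhood of $\Phi$. For the corresponding $Y$, the real locus is the graph of a small normal vector field along $\Phi^{-1}(0)$ which vanishes on $\RR Z$. This gives (i). It also shows that $\chi(\RR Y)$ does not depend on $k$.

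Let $X'$ be the blow-up of $\hX$ along $Z$. For large $k$, the space $H^0(I_Z(k))$ is a very ample linear system on $X'$. For general equations, the first $r-1$ define a smooth threefold $W\subset X'$, and the last one defines a smooth hyperplane section of $W$. The twisted conormal bundle of $Z$ is globally generated of rank $r+1$, so $r$ general sections are independent at every point of the curve $Z$. Hence $Y$ is smooth, and this hyperplane section maps isomorphically onto $Y$. By the Lefschetz theorem, $H^2(\CC W;\QQ)=H^2(\CC X';\QQ)$ and $V(W)=V(\hX)$.

We check the hypothesis of Lemma \ref{lem density}. The involution $c$ exchanges Hodge types, so its trace on odd cohomology is zero. Its trace on $H^2(\CC Y)$ is therefore $\chi(\RR Y)-2$, and its trace on $H$ does not depend on $k$. We have
$$2\,(\dim H_+-\dim H^{2,0})=\dim H^{1,1}+\operatorname{tr}(c|H).$$
By Noether's formula and adjunction,
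$$h^{1,1}(Y)\geqslant\frac{5c_2(Y)-c_1(Y)^2}{6}\sim\frac{3r^2+5r}{12}\,\hat h^{r+2}\,k^{r+2}.$$
So $\dim H^{1,1}=h^{1,1}(Y)-h^{1,1}(X')$ tends to infinity with $k$, and the hypothesis holds for large $k$. A small change of the last equation now gives (ii), and preserves all the open conditions.
\end{proof}

\section{Proof of the existence theorems}\label{sec proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{thm surface}]
We use the notation of sections \ref{sec pencil} to \ref{sec divisors}. We look for a link $\gamma'$ near $\gamma$, and for holomorphic families of divisors $\delta_\pm(t)$ over $\Delta_\pm$, such that
$$\delta_+(t)=\gamma'_t+\delta_-(t)\qquad\text{for }t\in\TT.$$

\medskip\noindent\emph{Step 1: the equation.}
Choose a tubular neighborhood of $\gamma$ in $\RR\wY$ whose fibers lie in the fibers of $\phi$. A small real vector field $\xi$ along $\gamma$, tangent to the fibers, then defines a link $\gamma_\xi$ with $\phi\circ\gamma_\xi=\phi\circ\gamma$. Our unknown is a small pair $u=(\xi,\eta)$ of class $\HH$, where
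$$\eta=(\eta_1,\eta_2):\TT\to\CC^\kappa\times\CC^{d-b-\kappa}$$
extends holomorphically over $\Delta_-$.

Define a small section $v_\xi$ of $R$ over $\TT$ by $\exp v_\xi(t)=[\gamma_{\xi,t}-\gamma_t]\in\mathcal P^0$. View $\eta_1$ as a section of $R$, and put $v=v_\xi+\eta_1$. Since $L_+\simeq L_-(Z_\gamma)$, there is a unique $w:\TT\to\CC^{d-\kappa}$ such that
\begin{equation}\label{eq jump}
\chi_+(t,v(t),w(t))=\gamma_{\xi,t}+\chi_-(t,\eta(t)).
\end{equation}
We use the trivialization of $R$ over $U_+$ to view $(v,w)$ in $\HH^d$. The map $u\mapsto(v,w)$ is given pointwise by smooth functions, so it is smooth. At $u=0$ its value is $(0,w_0)$, where $w_0$ is holomorphic near $\TT$.

Let $\Pi$ be the projection of $\HH$ onto the space $\HH_{<0}$ of series with only negative Fourier modes. Set
$$\Psi(u)=(\Pi v,\Pi w).$$
We want $\Pi v=0$, and we want $\Pi w$ to be a polynomial in $t^{-1}$.

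\medskip\noindent\emph{Step 2: the first component.}
Consider the closed real subspace
$$\mathbb E=\{y\in\HH_{<0}^\kappa\ :\ \langle y,\Omega\rangle\in\RR\text{ for all }\Omega\in V(Y,D)\}.$$
By fact (a), $\langle\Pi v,\Omega\rangle=\langle v_\xi,\Omega\rangle$. By fact (b), applied along the path of real links $\gamma_{\lambda\xi}$ with $0\leqslant\lambda\leqslant1$, this number is real. So $\Psi$ takes its values in $\mathbb E\times\HH_{<0}^{d-\kappa}$.

The differential of $\Pi v$ at $u=0$ is onto $\mathbb E$. Indeed, let $y\in\mathbb E$. The fibers are transverse to $\gamma$, and no nonzero form of $V(Y,D)$ vanishes along $\gamma$. So there is a real field $\xi$, tangent to the fibers, with $\int_\Gamma\Omega(\xi,\dot\gamma)=\langle y,\Omega\rangle$ for all $\Omega$. Let $\dot v$ be the derivative of $v_\xi$ in this direction. By (a) and (b), $y-\dot v=v_++v_-$. The direction $(\xi,\eta)$ with $\eta_1=v_-$ is sent to $y$.

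\medskip\noindent\emph{Step 3: the cokernel has finite dimension.}
The divisor $\gamma_t$ consists of distinct smooth points of $Y_t$, and is disjoint from $\chi_-(t,0,0)$. Addition of divisors is a local biholomorphism at such a pair. Trivialize the complex bundle over $\TT$ with fiber $\bigoplus_{x\in\gamma_t}T_xY_t$. By \eqref{eq jump}, the differential of $u\mapsto(v,w)$ at $0$ is then multiplication by a smooth loop $G:\TT\to GL_d(\CC)$.

In this trivialization, conjugation has the form $x\mapsto J\bar x$ for a smooth loop of matrices $J$. For any $x\in\HH_{<0}^b$, the field $\xi=x+J\bar x$ is real. For $(x,\eta)\in\HH_{<0}^d$ we get
$$d\Psi(x+J\bar x,\eta)=\Pi\,G(x,\eta)+\Pi\,G(J\bar x,0).$$
The commutator of $\Pi$ with multiplication by a smooth function is compact. Hence the first term, a Toeplitz operator with invertible symbol, is Fredholm. The second term is compact for the same reason, because $\Pi\bar x=0$. So the image of $d\Psi$ contains a closed subspace of finite codimension, and is itself closed of finite codimension.

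By Step 2, the subspace $0\times\HH_{<0}^{d-\kappa}$ maps onto the cokernel of $d\Psi$ in $\mathbb E\times\HH^{d-\kappa}_{<0}$. Polynomials in $t^{-1}$ are dense in $\HH_{<0}^{d-\kappa}$. So some finite dimensional space $\mathbb F$ of such polynomials already maps onto the cokernel. The map
$$(u,e)\longmapsto\Psi(u)-(0,e),\qquad e\in\mathbb F,$$
is then a submersion at $(0,0)$, where its value is $(0,\Pi w_0)$.

Let $P$ be a Laurent polynomial close enough to $w_0$ in $\HH^{d-\kappa}$. By the implicit function theorem, there is a pair $(u,e)$ with
\begin{equation}\label{eq solution}
\Pi v=0,\qquad\Pi(w-P-e)=0,
\end{equation}
and we can take $(u,e)\to0$ as $P\to w_0$. Thus $v$ and $w-P-e$ extend holomorphically over $\Delta_+$. By the maximum principle, they tend to $0$ uniformly on $\Delta_+$ as $P\to w_0$. In particular $w$ extends meromorphically, with a pole at most at $0$.

\medskip\noindent\emph{Step 4: the curve.}
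Put $\delta_+(t)=\chi_+(t,v(t),w(t))$ for $0<|t|\leqslant1$, and $\delta_-(t)=\chi_-(t,\eta(t))$ for $t\in\Delta_-$. Over the open unit disc, $\exp(v)\nu_+$ defines a holomorphic line bundle. The function $w$ defines a meromorphic section of it, with poles only along $Y_0$. So the divisors $\delta_+(t)$ sweep out a curve which extends across $Y_0$, contains no fiber, and meets $D'$ only on $Y_0$.

For $t\in\Delta_+$ near $\TT$, the divisor $\delta_+(t)$ splits into $b$ distinct points near $\gamma_\xi$ and a residual divisor disjoint from them. Both parts are holomorphic in $t$ and continuous up to $\TT$. By \eqref{eq jump}, the residual part equals $\delta_-(t)$ on $\TT$. By Morera's theorem, it continues $\delta_-$ holomorphically across $\TT$. The $b$ points sweep out a smooth collar with real boundary $\gamma_\xi$. By Schwarz reflection, this boundary is real analytic.

We have obtained an effective divisor $S$ on $\wY\setminus\gamma_\xi$, with no vertical component, which near $\gamma_\xi$ is just this collar.

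\medskip\noindent\emph{Step 5: irreducibility.}
We now choose $P$. Take a smooth fiber $Y_{t_0}$ with $t_0\neq0$ and $t_0\notin\overline{U_-}$. Let $\sigma$ be a section of $L_+$ on $Y_{t_0}$ which equals the trivialization on $D'$. The bundle $L_+(-D')$ has no base point on $Y_{t_0}$. So some section $\sigma'$ of $L_+$ vanishes on $D'$ and has no common zero with $\sigma$. The divisors of $\sigma+z\sigma'$, for $z\in\CC$, have the form $\chi_+(t_0,0,w_1+zw_2)$. They are the fibers of a function of degree $d$ on a connected curve. Hence there are finitely many loops in the $z$-plane, avoiding the branch points, whose monodromies generate a transitive group.

Set $w_*(t)=w_1+w_2(t-t_0)/\varepsilon$. For small $\varepsilon$, the divisors $\chi_+(t,0,w_*(t))$ have the same monodromies along the loops $t=t_0+\varepsilon z$. These loops lie in a small closed disc $B$, disjoint from $0$ and from $\overline{U_-}$. We fix such an $\varepsilon$. The monodromies do not change under uniformly small perturbations of $(0,w_*)$ on $B$.

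By Runge's theorem, there are Laurent polynomials $P$ which converge uniformly to $w_0$ on a closed annulus around $\TT$, and to $w_*$ on $B$. For the corresponding solutions of \eqref{eq solution}, the pair $(v,w)$ tends to $(0,w_*)$ on $B$. So eventually $S$ is reduced and irreducible over the punctured disc. Every component of $S$ over $\Delta_-$ continues across $\TT$. Hence $S$ is reduced and irreducible.

The normalization of its closure is a connected compact Riemann surface with boundary $\gamma_\xi$. Its double is a real curve of type I, which maps to $Y$ by reflection. The divisors $S$ and $cS$ are distinct, since near $\gamma_\xi$ they lie over opposite sides of $\TT$. So this map is birational onto its image, and $S$ is an oriented real curve. It meets $D$ only on $\{s=0\}$, that is, at zeros of $s_0$.

\medskip\noindent\emph{Step 6: the homology class.}
For $0\leqslant\lambda\leqslant1$, let $v^\lambda$ be the harmonic extension of $v_{\lambda\xi}+\lambda\eta_1$ over $\Delta_+$. The sections $\exp(v^\lambda)\nu_+$ and $\exp(\lambda\eta_1)\nu_-$ define continuous line bundles over $\Delta_+$ and $\Delta_-$. Over $\TT$ they differ by $\OO(\gamma_{\lambda\xi,t})$, through a unique isomorphism which respects the trivializations. So they glue to a line bundle on $\wY\setminus\gamma_{\lambda\xi}$, which depends continuously on $\lambda$.

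For $\lambda=0$ this bundle is $L$. For $\lambda=1$ it has a section with divisor $S-mY_0$, for some integer $m$. By Lemma \ref{lem bundle}, $[S]=\Sigma+mkh$ in $H_2(\CC Y,\Gamma)$.

Finally, $\xi$ is as small as we like in $W^{\ell,2}$, and $\ell$ is arbitrary. This gives convergence in $C^\infty$.
\end{proof}

\subsection{Higher dimension}

\begin{proof}[Proof of Theorem \ref{thm main}]
The case $n=2$ is Theorem \ref{thm surface} with $D=\emptyset$. Let $n\geqslant3$ and assume (i). We shall lift $\gamma$ and $\Sigma$ to a surface, in such a way that all the periods on that surface vanish.

\medskip\noindent\emph{Step 1: a real membrane.}
Let $g:Z\to X$ be a real curve which carries the double of $\Sigma$. Put $A=\Gamma\sqcup\CC Z$, mapped to $\CC X$ by $\gamma$ and $g$. The double vanishes in $H_2^-(\CC X,A)$. By \eqref{eq s1}, the image of $\Sigma$ in $H_2(\CC X,A)$ comes from a class $T\in H_2^\inv(\CC X,A)$.

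The boundary of $\rho(T)\in H_2(\RR X,\RR A;\ZZ/2)$ is the sum of $\Gamma$ and some components of $\RR Z$. Unoriented bordism agrees with mod $2$ homology in degree $1$, and maps onto it in degree $2$. So $\rho(T)$ is represented by a smooth map $f:F\to\RR X$ from a compact surface with exactly this boundary. By adding spheres mapped to points, we arrange that $f(F)$ meets every component of $\RR X$.

Enlarge $F$ by outer collars to a surface $F'$. On a neighborhood $\Gamma\times[-\varepsilon,\varepsilon]$ of $\Gamma$ in $F'$, we may assume that $f(\theta,u)=\exp_{\gamma(\theta)}(u\,\xi(\theta))$, with $\xi$ as in Lemma \ref{lem correcting}. The correcting family of $\gamma$ then consists of graphs in this strip.

\medskip\noindent\emph{Step 2: an embedding with trivial normal bundle.}
Let $\hX=X\times\PP^N$, with $N$ large and divisible by $4$, and let $p:\hX\to X$ be the projection. Embed $Z$ in $\PP^N$ by a real map $\iota$ such that $\iota^*\OO(1)$ is $g^*K_X$ times the square of a real line bundle. We view $Z$ in $\hX$ through $(g,\iota)$.

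The class $w_1(\RR\PP^N)$ generates $H^1(\RR\PP^N;\ZZ/2)$, and its pullback to $\RR Z$ is $g^*w_1(\RR X)$. Also, $w_1(F')$ vanishes on $\partial F$. So there is a map $f_1:F'\to\RR\PP^N$, equal to $\iota$ on $\partial F\cap\RR Z$, with
$$f_1^*w_1(\RR\PP^N)=w_1(F')+f^*w_1(\RR X).$$
The stable normal bundle of $\hat f=(f,f_1)$ has $w_1=0$.

The stable normal bundle of a plane $\{x\}\times\RR\PP^2$ has $w_1=0$ and $w_2\neq0$, because $\binom{N-2}{2}$ is odd. On each closed component of $F'$ where $w_2\neq0$, we take the connected sum with such a plane. This kills $w_2$, and does not change the class of the projection to $\RR X$. Now perturb $\hat f$, keeping it fixed on $\partial F\cap\RR Z$, to an embedding which meets $\RR Z$ nowhere else. Its normal bundle has rank at least $3$ and $w_1=w_2=0$, so it is trivial.

We now have an equivariant embedding $A\subset\CC\hX$. Up to a small homotopy of $\gamma$, it lifts the map $A\to\CC X$, and $p_*[F]=\rho(T)$.

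\medskip\noindent\emph{Step 3: lifting $T$ to $\hX$.}
A real point of $\PP^N$ gives a section $X\subset\hX$ of $p$, and $H_i(\CC\hX,\CC X)=0$ for $i\leqslant1$. By Lemma \ref{lem smith}, $p_*$ is bijective on $H_0^+$ and $H_1^+$. It is surjective on $H_2^+$ because of the section. By the five lemma,
$$p_*:H_i^+(\CC\hX,A)\to H_i^+(\CC X,A)$$
is bijective for $i=1$ and surjective for $i=2$.

Compare the long exact sequences of \eqref{eq s3} for $\hX$ and $X$. The obstruction to lifting $[F]$ to $H_2^\inv(\CC\hX,A)$ lies in $H_1^+(\CC\hX,A)$. It vanishes because its projection does. The projection of a lift differs from $T$ by a class coming from $H_2^+(\CC X,A)$, and we can correct this by surjectivity. We obtain $\widehat T\in H_2^\inv(\CC\hX,A)$ with $\rho(\widehat T)=[F]$ and $p_*\widehat T=T$.

\medskip\noindent\emph{Step 4: moving the filling onto a surface.}
Apply Proposition \ref{prop auxiliary} to $Z$ and $F'$, with $\hat h=h\boxtimes\OO(1)$ and $r=n+N-2$. After a small isotopy which fixes $F'\cap\RR Z$, both $A$ and $F'$ lie in a surface $Y$.

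We may also assume that $p|_Y$ is birational onto its image. Indeed, the pairs formed by a system of equations and a point $y\in Y\setminus p^{-1}(g(Z))$ make up an irreducible variety. It is an open condition that the fiber of $p|_Y$ through $y$ be the reduced point $y$. For large $k$ this condition can be met, because $r\geqslant N+1$. So it holds at a general point of a general $Y$.

The Lefschetz theorem gives $H_i(\CC\hX,\CC Y)=0$ for $i\leqslant2$. Moreover $\RR Y$ meets every component of $\RR\hX$. By Lemma \ref{lem smith}, $H_2^+(\CC\hX,\CC Y)=0$, so $\rho$ is injective on $H_2^\inv(\CC\hX,\CC Y)$. Since $F\subset\RR Y$, the image of $\widehat T$ in this group is zero. Hence $\widehat T$ comes from a class $T_Y\in H_2^\inv(\CC Y,A)$.

For $M=\CC Y$ and $M=\CC X$, consider the exact sequence
$$H_2(\CC Z)\to H_2(M,\Gamma)\to H_2(M,A)\to H_1(\CC Z).$$
The map $p_*$ is the identity on the outer terms. So the image of $T_Y$ in $H_2(\CC Y,A)$ lifts to a filling $\Sigma_Y\in H_2(\CC Y,\Gamma)$ with $p_*\Sigma_Y=\Sigma$. By \eqref{eq s1}, the double of $\Sigma_Y$ vanishes in $H_2^-(\CC Y,A)$, so it comes from $Z$. Thus $\Sigma_Y$ has algebraic double in $Y$, and its period is real.

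\medskip\noindent\emph{Step 5: cancelling the periods.}
The graphs of Step 1 now form a family of links in $\RR Y$. They all coincide over the arc where the functions $\psi_j$ vanish. We perturb this common arc slightly within the strip, so that it passes through enough general points of $Y$. The links are then regular in $Y$, and they meet the open set on which $p|_Y$ is an embedding.

The projection of this family is as close as we like to the correcting family of $\gamma$. So it contains a link $\gamma_Y$ such that $p\circ\gamma_Y$ is close to $\gamma$ and $\per(p\circ\gamma_Y,\Sigma)=0$. Since $V(\hX)=V(X)$, this says that $\per(\gamma_Y,\Sigma_Y)$ lies in the annihilator of $V(\hX)$ in $V(Y)^*$.

By Proposition \ref{prop auxiliary}(ii), there are invariant classes $v\in H_2(\CC Y)$ with $p_*v=0$ such that $\per(\gamma_Y,\Sigma_Y+v)$ is arbitrarily small. A correcting family in $Y$ then gives a regular link $\gamma'_Y$, arbitrarily close to $\gamma_Y$, with $\per(\gamma'_Y,\Sigma_Y+v)=0$.

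By Theorem \ref{thm surface}, $\gamma_Y'$ is a limit of oriented real curves of $Y$ with classes in $\Sigma_Y+v+\ZZ\,\hat h|_Y$. The projection $p$ is birational on these curves, so their images are oriented real curves of $X$. Their boundaries are as close to $\gamma$ as we like. Finally,
$$p_*(\hat h|_Y)=k^r\binom{n+N-1}{N}h^{n-1},$$
so their classes lie in $\Sigma+\ZZ h^{n-1}$. This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW}
O.~Benoist and O.~Wittenberg.
\newblock On the integral Hodge conjecture for real varieties, II.
\newblock {\em J. \'Ec. polytech. Math.}, 7:373--429, 2020.

\bibitem{BW2}
O.~Benoist and O.~Wittenberg.
\newblock The tight approximation property.
\newblock {\em J. Reine Angew. Math.}, 776:151--200, 2021.

\bibitem{Bl}
T.~Blomme.
\newblock Refined count of oriented real rational curves.
\newblock arXiv preprint, July 2021.

\bibitem{BK}
J.~Bochnak and W.~Kucharz.
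\newblock The Weierstrass approximation theorem for maps between real algebraic varieties.
\newblock {\em Math. Ann.}, 314:601--612, 1999.

\bibitem{De}
P.~Deligne.
\newblock La conjecture de Weil, II.
\newblock {\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem{HL}
F.~R. Harvey and H.~B. Lawson, Jr.
\newblock Boundaries of positive holomorphic chains and the relative Hodge question.
\newblock arXiv:math/0610533, 2006.

\bibitem{IM}
I.~Itenberg and G.~Mikhalkin.
\newblock Area in real K3-surfaces.
\newblock {\em EMS Surv. Math. Sci.}, 8:217--235, 2021.

\bibitem{IS}
I.~Itenberg and E.~Shustin.
\newblock Quantum index, Arnold--Rokhlin surfaces, and real enumerative geometry.
\newblock arXiv:2607.21251, 2026.

\bibitem{Kh}
V.~M. Kharlamov.
\newblock The topological type of nonsingular surfaces in $\RR P^3$ of degree four.
\newblock {\em Funct. Anal. Appl.}, 10:295--305, 1976.

\bibitem{Kl}
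S.~L. Kleiman.
\newblock The Picard scheme.
\newblock In {\em Fundamental algebraic geometry}, Math. Surveys Monogr. 123. Amer. Math. Soc., 2005.

\bibitem{Le}
S.~Lefschetz.
\newblock {\em L'analysis situs et la g\'eom\'etrie alg\'ebrique}.
\newblock Gauthier-Villars, 1924.

\bibitem{Mi}
G.~Mikhalkin.
\newblock Quantum indices and refined enumeration of real plane curves.
\newblock {\em Acta Math.}, 219(1):135--180, 2017.

\bibitem{Ro}
V.~A. Rokhlin.
\newblock Complex topological characteristics of real algebraic curves.
\newblock {\em Russian Math. Surveys}, 33(5):85--98, 1978.

\bibitem{Vo}
C.~Voisin.
\newblock {\em Hodge theory and complex algebraic geometry, II}.
\newblock Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
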